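\documentclass{amsart}
\usepackage{amssymb,float}
\usepackage[a4paper,margin=1in]{geometry}
\let\ge\geqslant
\let\le\leqslant
\newcommand\mf\mathfrak
\newcommand\mr\mathrm
\newcommand\mb\mathbf
\newcommand\bb\mathbb
\newcommand\g{\mathfrak g}
\newcommand\s{^{\mathrm s}}
\newcommand\n{^{\mathrm n}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Res{Res}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Question}{Question}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Cyclic elements and monodromy groups of Kloosterman sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that cyclic elements classify the least irregular connections on the
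punctured line with a given unipotent monodromy, and that minimal reducing
subalgebras come from their differential Galois groups. We then find the
monodromy groups of all of Yun's unipotent Kloosterman sheaves for split simple
groups, in characteristic greater than the Coxeter number. For these groups
this answers a question of Yun.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a complex semisimple Lie algebra with adjoint group $G$, and let
$\mf s=\{e,h,f\}$ be an $\mf{sl}_2$-triple in $\g$, with centralizer $Z(\mf s)$
in $G$. Write $\g_j$ for the $j$-eigenspace of $\ad h$. The largest $d$ with
$\g_d\ne0$ is the \emph{depth} of $f$, and the elements $f+E$ with
$0\ne E\in\g_d$ are the \emph{cyclic elements}. They go back to Kostant \cite{K}
and Springer \cite{S}, and their general theory is due to Elashvili, Kac and
Vinberg \cite{EKV}.

Suppose that $d$ is even. A semisimple subalgebra $\mf q$, normalized by $\mf s$,
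is \emph{reducing} if $Z(\mf s)(\mf q\cap\g_d)$ is dense in $\g_d$. If no proper
subalgebra is reducing, $f$ is \emph{irreducible}. Jibladze and Kac \cite{JK}
proved that the minimal reducing subalgebras are conjugate. From this they
obtained a normal form, which presents any nilpotent element as a sum of
irreducible nilpotent elements of commuting subalgebras.

We start from a coincidence. For $E\in\g_d$ consider the $G$-connection on
$\bb C^\times$
\begin{equation}\label{eq:nabla}
\nabla_E=z\partial_z+f+zE.
\end{equation}
For principal $f$ its differential Galois group was found by Frenkel and Gross
\cite{FG}, and their list of groups is the list of minimal reducing subalgebras
for principal nilpotent elements. Outside small characteristics, the same list
gives the monodromy groups of the Kloosterman sheaves, by Katz \cite{Ka1} and
Heinloth, Ng\^o and Yun \cite{HNY}.

Yun \cite{Y} attached a generalized Kloosterman sheaf $\mr{Kl}_{\mb P}(1,\phi)$
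to each admissible parahoric subgroup $\mb P$ and stable functional $\phi$, that
is, to the data defining the epipelagic representations of Reeder and Yu
\cite{RY}. The sheaves of \cite{HNY} correspond to the Iwahori subgroup. He
posed the following problem \cite[\S1.3]{Y}.

\begin{Question}\label{q:yun}
Is the global monodromy group of $\mr{Kl}_{\mb P}(1,\phi)$ independent of
$\phi$, and how is it determined by $\mb P$?
\end{Question}

The counterparts of these sheaves over $\bb C$ are the $\theta$-connections,
which include \eqref{eq:nabla}. For stable gradings with Kac coordinate $s_0=1$,
their rigidity and their relation with Yun's construction were established in
\cite{C}, \cite{CY}, and the local monodromy of the sheaves was found in
\cite{XY}. To our knowledge, apart from examples, the global groups have been
known only in the Coxeter case; see also \cite{KS}. In the present paper we
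determine the Galois groups of all the connections \eqref{eq:nabla}, and we
answer Question \ref{q:yun} for split groups.

Denote by $\mathcal C(f)$ the set of isomorphism classes of algebraic
$G$-connections on $\bb C^\times$ which have a regular singularity at $0$, with
monodromy conjugate to $\exp f$, and slope at most $2/(d+2)$ at $\infty$. Our
first main result holds for every $f\ne0$, and its proof uses no classification.

\begin{Theorem}\label{thm:A}
\begin{itemize}
\item[(a)] The map $E\mapsto\nabla_E$ induces a bijection
$\g_d\git Z(\mf s)\to\mathcal C(f)$. The class of $\nabla_0$ is regular singular
at $\infty$, and all other classes have slope exactly $2/(d+2)$.
\item[(b)] If the orbit $Z(\mf s)E$ is closed, then the differential Galois
group of $\nabla_E$ is connected, and its Lie algebra is generated by $f$ and
$E$. This Lie algebra is a direct sum of ideals $\mf q_E\oplus\bb Cf\n$, where
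$\mf q_E$ is semisimple and $f\n\in\g_{-2}$ (either may be zero).
\item[(c)] If $d$ is even and $E$ is generic, then $\mf q_E$ is a minimal
reducing subalgebra for $f$. In particular, $f$ is irreducible if and only if
the generic $\nabla_E$ has Galois group $G$.
\end{itemize}
\end{Theorem}

In the remaining results $\g$ is simple, with root system $R$, Weyl group $W$
and Coxeter number $\mathsf h$, and $G$ is simply connected. By a \emph{local
system} we mean either a $G$-connection on $\bb G_m$ over $\bb C$, or a
$G(\overline{\bb Q}_\ell)$-local system on $\bb G_m$ over an algebraically closed
field of characteristic $p\ne\ell$, where $p\nmid|W|$. We identify
$\overline{\bb Q}_\ell$ with $\bb C$. The \emph{monodromy group} $H\subseteq G$ is
the differential Galois group, resp.\ the Zariski closure of the image of the
fundamental group. The \emph{wild group} $P\subseteq H$ is the exponential torus,
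resp.\ the image of wild inertia, at $\infty$.

\begin{Theorem}\label{thm:B}
Let $m\ge2$ be an integer. Consider a local system such that
\begin{itemize}
\item[(i)] it is regular singular (resp.\ tame) at $0$, with monodromy $\exp f$,
where $(\ad f)^{2m}=0$;
\item[(ii)] its slopes at $\infty$ are at most $1/m$;
\item[(iii)] $H$ lies in no proper parabolic subgroup of $G$.
\end{itemize}
Then $(\g,m,f)$ occurs in Table \ref{tab:main}, the group $H$ is connected, and
$\Lie H$ is given by that table, with the following qualifications.
\begin{itemize}
\item[(1)] For $m=2$, rows \textup{II} and \textup{III} contain the same pairs
$(\g,f)$. Row \textup{II} applies if $P$ fixes a non-zero vector of the natural
module, and row \textup{III} applies otherwise.
\item[(2)] In rows \textup{I--IV}, an entry $\mf{so}_7$ (resp.\ $\mf{so}_8$) is
replaced by $\mr G_2$ (resp.\ $\mf{spin}_7$) if $P$ fixes a non-zero vector of a
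spin or half-spin module. For these entries, this always happens if $m=6$, and
never if $m=4$.
\item[(3)] For $\g=\mr E_6$, $m=3$, the entry is replaced by $\mr F_4$ if $P$
fixes a non-zero vector of the $27$-dimensional module.
\end{itemize}
\end{Theorem}

\begin{table}[H]\caption{Monodromy groups of local systems of slope $1/m$}
\label{tab:main}
\def\arraystretch{1.15}
\begin{tabular}{ll|l|l|l}
&$\g$&$m$&$f$&$\Lie H$\\\hline\hline
&$\mf{sl}_m$&odd&$(m)$&$\mf{sl}_m$\\
&$\mf{sl}_m$&even&$(m)$&$\mf{sp}_m$\\
&$\mf{sp}_{km}$&even&$(m^k)$&$\mf{sp}_m^{\oplus k}$\\\hline
I&$\mf{so}_{km+1}$, $k$ odd&even&$(m+1,m^{k-1})$&$\mf{so}_{km+1}$\\
II&$\mf{so}_{km+2}$, $k$ odd&even&$(m+1,m^{k-1},1)$&$\mf{so}_{km+1}$\\
III&$\mf{so}_{km}$, $k$ even&even&$(m+1,m^{k-2},m-1)$&$\mf{so}_{km}$\\
IV&$\mf{so}_{km+1}$, $k$ even&even&$(m+1,m^{k-2},m-1,1)$&$\mf{so}_{km}$\\\hline
&$\mr G_2$&$2,6$&$\tilde{\mr A}_1$, $\mr G_2$&$\mr G_2$\\
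&&$3$&$\mr G_2(a_1)$&$\mr A_2$\\\hline
&$\mr F_4$&$3,6,12$&$\tilde{\mr A}_2+\mr A_1$, $\mr F_4(a_2)$, $\mr F_4$&$\mr F_4$\\
&&$8$&$\mr F_4(a_1)$&$\mr B_4$\\
&&$2,4$&$\mr A_1+\tilde{\mr A}_1$, $\mr F_4(a_3)$&$\mr D_4$\\\hline
&$\mr E_6$&$3,9$&$2\mr A_2+\mr A_1$, $\mr E_6(a_1)$&$\mr E_6$\\
&&$6,12$&$\mr E_6(a_3)$, $\mr E_6$&$\mr F_4$\\\hline
&$\mr E_7$&$2,6,14,18$&$4\mr A_1$, $\mr E_7(a_5)$, $\mr E_7(a_1)$, $\mr E_7$&$\mr E_7$\\\hline
&$\mr E_8$&$2,3,4,5$&$4\mr A_1$, $2\mr A_2+2\mr A_1$, $2\mr A_3$, $\mr A_4+\mr A_3$&$\mr E_8$\\
&&$6,8,10,12$&$\mr E_8(a_7)$, $\mr A_7$, $\mr E_8(a_6)$, $\mr E_8(a_5)$&$\mr E_8$\\
&&$15,20,24,30$&$\mr E_8(a_4)$, $\mr E_8(a_2)$, $\mr E_8(a_1)$, $\mr E_8$&$\mr E_8$
\end{tabular}
\end{table}

Nilpotent orbits are named as in \cite{CM}, and in rows I--IV we have
$\g=\mf{so}_N$ with $N\ge7$. Each $f$ in the table has depth $2m-2$ or $2m-1$.
The cases of even depth with $H=G$ are exactly the irreducible nilpotent
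elements of \cite[Table 1]{JK}. The cases of odd depth extend that list to
elements of nilpotent type.

\begin{Theorem}\label{thm:C}
Let $\mb G$ be a split simple adjoint group over a finite field of
characteristic $p>\mathsf h$, with dual group $G$. Let $\mb P$ be an admissible
parahoric subgroup, $m$ the associated regular elliptic number, and $\phi$ a
stable functional. Then $\mr{Kl}_{\mb P}(1,\phi)$ satisfies \textup{(i)--(iii)},
so that Theorem \ref{thm:B} gives its geometric monodromy group. The condition
on $P$ in \textup{(1)--(3)} holds if and only if a weight of the module in
question is orthogonal to $\phi$.
\end{Theorem}

Here weights of $G$ are viewed as cocharacters of the maximal torus of $\mb G$
centralizing $\phi$. Thus the monodromy group depends on $\mb P$ only, except
when $m=2$ and $G$ has type $\mr B_3$, $\mr B_4$ or $\mr D_{2j}$, or $m=3$ and
$G=\mr E_6$. In these cases it drops on a hypersurface in the stable locus. For
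$\mr E_7$ and $\mr E_8$ it is always $G$. Whenever it is $G$, Deligne's
equidistribution theorem yields the Sato--Tate law for the Frobenius classes,
with respect to the compact form of $G$.

Some restriction on $p$ is necessary, as the case $p=2$ of \cite{Ka1} shows. We
do not treat non-split groups, or a non-trivial multiplicative character at $0$.

Theorem \ref{thm:A} is proved in Sections \ref{sec:hom} and \ref{sec:cyc},
Theorem \ref{thm:B} in Sections \ref{sec:gen}--\ref{sec:exc}, and Theorem
\ref{thm:C} in Section \ref{sec:kl}.

\section{Differential Galois groups of homogeneous connections}\label{sec:hom}

Fix a compact form of $G$. Let $a\mapsto a^*$ be the antilinear anti-involution
of $\g$ which is $-1$ on its Lie algebra. Every $G$-module has a positive
definite Hermitian form for which $a^*$ is the adjoint of $a$. We take Galois
groups at the base point $z=1$. Thus a subspace of a $G$-module $V$ is
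$\Gal(\nabla)$-stable exactly when it is the fibre at $1$ of a subconnection of
$V[z^{\pm1}]$.

\begin{Theorem}\label{thm:hom}
Let $x=x^*\in\g$ and $\nu>0$. Let $A(z)=\sum_{i\ge0}A_iz^i\in\g[z]$, where
$[x,A_i]=(\nu-i)A_i$. Suppose that $X=A(1)$ commutes with $X^*$. Let $Q$ be the
smallest algebraic subgroup of $G$ whose Lie algebra contains all the $A_i$.
Then $Q$ is reductive, and $\Gal(z\partial_z+A)=Q$.
\end{Theorem}

\begin{proof}
By Chevalley's theorem, to prove the equality it suffices to show that the two
groups stabilize the same lines in every $G$-module $V$. A $Q$-stable line
clearly spans a subconnection. Conversely, a subconnection of rank one has a
generator $v\in V[z]$ with $v(0)\ne0$, and
\begin{equation}\label{eq:line}
(z\partial_z+A)v=\lambda v,\qquad \lambda=\sum_k\lambda_kz^k\in\bb C[z].
\end{equation}
Since $A_0$ is nilpotent, $\lambda_0=0$. We shall show that $v$ is constant. Then
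every $A_i$ preserves $\bb Cv$, as required.

Grade $V[z]$ by the eigenvalues of $z\partial_z+x$, so that $A$ has degree $\nu$.
Evaluation at $z=1$ is injective on each graded piece. Let $v_\gamma$ be the
components of $v$ and put $u_\gamma=v_\gamma(1)$. Then \eqref{eq:line} reads
\begin{equation}\label{eq:comp}
(\gamma-x)u_\gamma+Xu_{\gamma-\nu}=\sum_{k\ge1}\lambda_ku_{\gamma-k}.
\end{equation}
Let $\delta$ be the top degree of $v$, and $u=u_\delta$. Comparing top degrees
gives $\deg\lambda\le\nu$ and $Xu=cu$, where $c=\lambda_\nu$ (and $c=0$ if
$\nu\notin\bb Z$). As $X$ is a normal operator, $u$ is orthogonal to $(X-c)V$.

Suppose that $\lambda_k\ne0$ for some $k<\nu$, and take the largest such $k$. For
$\gamma=\delta+k$, equation \eqref{eq:comp} gives $\lambda_ku\in(X-c)V$, which is
impossible. Hence $\lambda=cz^\nu$. Now $\gamma=\delta$ gives
$(\delta-x)u\in(X-c)V$. Write $v_\delta=\sum_{i\ge0}z^iw_i$. Then
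$xw_i=(\delta-i)w_i$, so the $w_i$ are mutually orthogonal, and
\[
0=\langle(\delta-x)u,u\rangle=\sum_i i\,\|w_i\|^2.
\]
Thus $v_\delta=u$ is constant. Since $Au=cz^\nu u$, it is a solution of
\eqref{eq:line}, and so is $v-u$. By induction on the number of components, $v$
is constant.

Finally, $X$ lies in a $*$-stable Cartan subalgebra. The algebraic hull of
$\bb CX$ is a rational subspace of it, hence contains $X^*$. So
$X^*\in\Lie Q$. As $\Lie Q$ is $\ad x$-stable, it contains all the $A_i^*$.
Therefore $Q$ is $*$-stable, hence reductive.
\end{proof}

\begin{Remark}
The hypotheses and the group $Q$ do not change if $A$ is multiplied by $z^j$,
$j\ge1$. This explains why the Airy connection $\partial_z+f+zE$, with $f$
principal, has the same Galois group as the Frenkel--Gross connection, as was
found in \cite{KS}.
\end{Remark}

\section{Cyclic elements and connections of minimal slope}\label{sec:cyc}

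In this section $G$ is adjoint. Let $G_0$ and $G_{\le0}$ be its connected
subgroups with Lie algebras $\g_0$ and $\g_{\le0}$. Put
\[
\nu=\frac2{d+2},\qquad x=-\frac h{d+2},\qquad U=\g_{-2}\oplus\g_d.
\]
Give $z^i\g_j$ the degree $i-j/(d+2)$. The parts of $\g[z^{\pm1}]$ of degree
$\ge0$, of degree $\ge\nu$, and of degree exactly $\nu$ are, respectively,
\begin{equation}\label{eq:degrees}
\g_{\le0}+z\g[z],\qquad \g_{\le-2}+z\g[z],\qquad \g_{-2}+z\g_d.
\end{equation}
For $X=f'+E'\in U$ put $\nabla(X)=z\partial_z+f'+zE'$. On a ramified cover, the
gauge transformation $z^x$ takes it to $z\partial_z+z^\nu X-x$. So its slope at
$\infty$ is at most $\nu$, with equality if $X$ is not nilpotent.

Both $\g_0$ and $U$ are components of the grading of $\g$ modulo $d+2$. We use
two standard facts on such gradings \cite{V}.
\begin{itemize}
\item[(V1)] The Jordan components $X\s$, $X\n$ of $X\in U$ lie in $U$. There is a
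cocharacter $y$ of $G_0$ which fixes $X\s$ and has weight $2$ on $X\n$. If $X$
and $h$ lie in a Levi subalgebra, $y$ can be chosen in it.
\item[(V2)] $G_0X\s$ is the unique closed orbit in the closure of $G_0X$.
\end{itemize}
Write $X\s=f\s+E\s$. Let $\mf q$ be the subalgebra generated by $f\s$ and $E\s$.
It is algebraic, as its generators are nilpotent. Let $Q$ be the corresponding
connected group and $\mf z$ the centralizer of $\mf q$. We call $X$ \emph{split}
if $X\n\in\g_{-2}$. In this case $X\n\in\mf z$, by comparison of degrees.

\begin{Lemma}\label{lem:split}
\begin{itemize}
\item[(a)] The algebra $\mf q$ is semisimple, and $\Gal\nabla(X\s)=Q$.
\item[(b)] If $X=f'+E'$ is split, then $\Gal\nabla(X)=Q\times\exp(\bb CX\n)$, and
its Lie algebra is generated by $f'$ and $E'$.
\item[(c)] Let $V\subseteq\mf z^\perp$ be an $h$-stable $\mf q$-submodule. Then
$\nabla(X\s)$ maps $V_{\le0}+zV[z]$ bijectively onto $V_{\le-2}+zV[z]$.
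\end{itemize}
\end{Lemma}

\begin{proof}
(a) Choose the compact form so that $h^*=h$. By (V2), we may assume that $X\s$
has minimal norm in its $G_0$-orbit, as in \cite{KN}. Then $[X\s,(X\s)^*]$ is
orthogonal to $\g_0$. It also lies in $\g_0$, hence vanishes. Now apply Theorem
\ref{thm:hom}. A reductive algebraic Lie algebra generated by nilpotent elements
is semisimple.

(b) The Galois group lies in $Q\times\exp(\bb CX\n)$ and projects onto both
factors. Its derived group is therefore $Q$, and so it is the whole product. The
algebraic subalgebra generated by $f'$ and $E'$ contains the Lie algebra of the
Galois group, and is contained in $\mf q\oplus\bb CX\n$.

(c) The map is injective, since by (a) a horizontal section gives a
$Q$-invariant vector of $V$. Let $M=V[z^{\pm1}]$, with the above degrees. As
$X\s$ is semisimple, $M=K\oplus J$, where $K$ and $J$ are the kernel and the
image of $\ad(f\s+zE\s)$. This operator maps $J_\gamma$ bijectively onto
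$J_{\gamma+\nu}$. For every $b\ge\nu$, the connection restricts to a map
\[
J_{[0,b]}\oplus K_{[0,b+\nu]}\longrightarrow
M_{[\nu,b+\nu]}=J_{[\nu,b+\nu]}\oplus K_{[\nu,b+\nu]},
\]
where the subscripts are ranges of degrees. The dimension of the source is at
least that of the target, so this injective map is onto. Let $b\to\infty$ and
use \eqref{eq:degrees}.
\end{proof}

\begin{Lemma}\label{lem:gauge}
Let $X=f\s+E\s\in U$ be semisimple. Let $\mu$ be a cocharacter of $G_0$ fixing
$X$, and $\mf n=\bigoplus_{k>0}\mf n(k)$ the sum of its positive weight spaces.
Suppose that $\nabla=\nabla(X)+B$, where $B\in\mf n[z]$, has residue in
$G_{\le0}f$. Then $\nabla\cong\nabla(X+f\n)$, where $f\n\in\mf z_{-2}$,
$f\s+f\n\in G_0f$ and $[\mf z_0,f\n]=\mf z_{-2}$.
\end{Lemma}

\begin{proof}
Let $u\in\mf n(k)[z]$ with $u(0)\in\g_{\le0}$. The gauge transformation $\exp u$
preserves the hypotheses. It subtracts $\nabla(X)u$ from the $k$-th component of
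$B$ and does not change the earlier ones. By Lemma \ref{lem:split}(c), we can in
this way remove the part of the $k$-th component in $\mf z^\perp$. On $\mf z[z]$
the operator $\nabla(X)$ is $z\partial_z$, so we can also remove the non-constant
terms of its part in $\mf z$. By induction on $k$, we reach a constant
$B\in\mf z_{\le-2}$.

Let $f\n$ be the component of $B$ in $\mf z_{-2}$. Then $f\s+f\n\in G_0f$, so
$\ad(f\s+f\n)$ maps $\g_j$ onto $\g_{j-2}$ for $j\le0$. It preserves $\mf z$ and
$\mf z^\perp$, hence $[f\n,\mf z_j]=\mf z_{j-2}$ for $j\le0$. It follows that $B$
is conjugate to $f\n$ under $\exp\mf z_{<0}$.
\end{proof}

The last condition in the lemma says that $f\n$ lies in the open orbit in
$\mf z_{-2}$ of the connected group $Z_0$ with Lie algebra $\mf z_0$. Consequently
\emph{the class of $\nabla$ depends only on $G_0X$}.

The next lemma is essentially \cite[Theorem 3.15]{DSJKV}. We include a uniform
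proof.

\begin{Lemma}\label{lem:closed}
If $Z(\mf s)E$ is closed, then $X=f+E$ is split.
\end{Lemma}

\begin{proof}
Take $y$ as in (V1); it lies in $\mf z_0$. Write $X\n=f'+E'+Y$, where
$f'\in\mf z_{-2}$, $E'\in\mf z_d$ and $Y\in\mf z^\perp$. Each term commutes with
$X\s$ and has $y$-weight $2$.

Let $w\in\mf z_2$. The element $[w,Y]\in\g_0\cap\mf z^\perp$ commutes with $X\s$,
hence with $\mf q$, and so is zero. Therefore $[w,f]=[w,X]=[w,f']$. Thus $\ad f'$
is injective on $\mf z_2$, and by duality $[\mf z_0,f']=\mf z_{-2}$. So $f'$ is
$Z_0$-conjugate to the element $f\n$ given by Lemma \ref{lem:gauge} for
$\nabla=\nabla(X)$ and $\mu=y$. In particular $f\s+f'\in G_0f$.

Since $h$ normalizes $\mf q$, we have $h=h\s+h'$ with $h\s\in\mf q$ and
$h'\in\mf z$. Project the relation $h\in[f\s+f',\g]$ to $\mf q$ and to $\mf z$. We
see that $(h\s,f\s)$ and $(h',f')$ belong to commuting, possibly zero,
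$\mf{sl}_2$-triples in $\mf q$ and $\mf z$. Hence the eigenvalues of $\ad h\s$ are
at most $d$.

Let $Y_c\ne0$ be a component of $Y$ of $h'$-weight $c$. Its projection to $\g_d$
is non-zero, for otherwise $Y_c$ would commute with $\mf q$. This projection has
$h\s$-weight $d-c$, so $c\ge0$. The cocharacter $y+h'$ therefore fixes $X\s+f'$
and has positive weights on $E'+Y$. So $X\s+f'$ lies in the closure of $G_0X$ in
\[
G_0f+\g_d\cong G_0\times^{Z(\mf s)}\g_d.
\]
By hypothesis $G_0X$ is closed in this set. Hence $X$ is $G_0$-conjugate to the
split element $X\s+f'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
(b) follows from Lemmas \ref{lem:closed} and \ref{lem:split}(b).

(a) By Lemma \ref{lem:gauge} with $\mu=y$, the class of $\nabla_E$ depends only
on $G_0(f+E)\s$. By (V2) it depends only on the image of $E$ in
$\g_d\git Z(\mf s)$. If $E\ne0$ has a closed orbit, then $f+E$ is split, hence
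not nilpotent, and the slope is $\nu$.

\emph{Injectivity.} Let $E$, $E'$ have closed orbits, and let $g(z)$ be an
isomorphism from $\nabla_E$ to $\nabla_{E'}$. For a faithful $G$-module $V$, it is
a horizontal section of $\End V$ for the $G\times G$-connection
$(\nabla_E,\nabla_{E'})$. So $g(1)$ is invariant under the Galois group of this
connection. By Lemma \ref{lem:split}(b) for $\g\oplus\g$, the element $g(1)$ fixes
$f$ and takes $E$ to $E'$. The centralizer of $f$ is the semidirect product of
$Z(\mf s)$ and a subgroup of $\exp\g_{<0}$. Hence $E'\in Z(\mf s)E$.

\emph{Surjectivity.} Let $\nabla\in\mathcal C(f)$. It extends to the affine line
with a logarithmic pole and residue conjugate to $f$. Since $G$-bundles on the
affine line are trivial, we may write $\nabla=z\partial_z+A$ with
\begin{equation}\label{eq:A}
A\in\g[z],\qquad A(0)\in G_{\le0}f.
\end{equation}
Fix a maximal torus $T\subseteq G_0$ and a Borel subgroup $B_T$ with
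$T\subset B_T\subseteq G_{\le0}$. For a rational point $x'\in\Lie T$, call a
connection \emph{$x'$-bounded} if every space $z^i\g_\alpha$ occurring in its
matrix ($\alpha$ a root or zero) satisfies $i+\alpha(x')\le\nu$.

By the theory of fundamental strata of Bremer and Sage \cite{BS}, a connection
of slope at most $\nu$ becomes $x'$-bounded, for some $x'$, after a gauge
transformation $g\in G(\bb C((z^{-1})))$. By the Birkhoff decomposition,
$g=knb$. Here $k$ lies in the parahoric subgroup defined by $i+\alpha(x')\le0$,
the element $n\in G(\bb C[z^{\pm1}])$ normalizes $T$, and $b\in G(\bb C[z])$
satisfies $b(0)\in B_T$. The factor $k$ preserves $x'$-boundedness, the factor
$n$ only changes $x'$, and the factor $b$ preserves \eqref{eq:A}. So we may assume
that $A$ itself is $x'$-bounded.

By \eqref{eq:degrees}, every $z^i\g_\alpha$ occurring in $A$ now satisfies
\[
i+\alpha(x')\le\nu\le i+\alpha(x).
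\]
Let $\mu_0$ be a cocharacter which is a positive multiple of $x-x'$. Then $A$ has
only non-negative $\mu_0$-weights, and its part of weight zero has degree exactly
$\nu$. This part is $f'+zE'$ for some $X=f'+E'\in U$. Choose $y$ for $X$ as in
(V1), commuting with $\mu_0$. For large $r$, Lemma \ref{lem:gauge} applies to
$X\s$ and $\mu=r\mu_0+y$. After conjugation by $G_0$ it gives
$\nabla\cong\nabla_E$ for some $E\in\g_d$.

(c) For even $d$ the $Z(\mf s)$-module $\g_d$ is orthogonal \cite{EKV}, so its
generic orbits are closed \cite{Lu}. For such $E$, the proof of Lemma
\ref{lem:closed} shows that $\mf s$ normalizes $\mf q_E$, and $E\in\mf q_E$. The
homomorphisms from a semisimple Lie algebra to $\g$ form finitely many
$G$-orbits. Hence the semisimple subalgebras normalized by $\mf s$ form finitely
many $Z(\mf s)$-orbits. A generic $E$ therefore lies in no non-reducing one, and
in a conjugate of each reducing one. In particular $\mf q_E$ is reducing.

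The elements $(\ad f)^jE$ generate an ideal of $\mf q_E$ with abelian quotient,
so they generate $\mf q_E$. Thus $\mf q_E$ lies in every reducing subalgebra
which contains $E$. This proves minimality.
\end{proof}

\section{Local systems of slope at most $1/m$}\label{sec:gen}

We turn to Theorem \ref{thm:B}. As in \cite{Ka1}, \cite{FG} and \cite{HNY}, the
tools are the Euler characteristic formula and lists of subgroups. The point is
that the resulting inequality is opposite to the following one, for every simple
factor of every semisimple group containing $H$.

\begin{Lemma}\label{lem:dim}
Let $\g$ be simple, $m\ge2$ and $(\ad f)^{2m}=0$. Then $\dim\g^f\ge|R|/m$, with
equality exactly for the triples $(\g,m,f)$ of Table \ref{tab:main}.
\end{Lemma}

\begin{proof}
The hypothesis means that $d\le2m-1$. Since $\dim\g^f\ge|R|/\mathsf h$, we may
assume $m\le\mathsf h$. For exceptional $\g$ the claim is read off from the depths
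in \cite[Tables 3--7]{JK} and the dimensions in \cite[\S8.4]{CM}.

For $\g=\mf{sl}_N$, $\mf{sp}_N$, $\mf{so}_N$, let $c_1\ge c_2\ge\cdots$ be dual to
the partition of $f$, and let $a$ be the number of odd parts. Then $\dim\g^f$
equals $\sum c_i^2-1$, $\frac12(\sum c_i^2+a)$, $\frac12(\sum c_i^2-a)$,
respectively. In the first two cases all parts are at most $m$. Hence
$\sum c_i^2\ge N^2/m$, with equality only for $(m^k)$. As $|R|=N^2-N$, resp.\
$N^2/2$, the claim follows.

For $\mf{so}_N$ we have $N>m$, and $2|R|$ is $(N-1)^2$ for odd $N$ and
$(N-1)^2-1$ for even $N$. All parts are at most $m$, except that for even $m$ one
part may be $m+1$. If $m$ is odd, then $a\le c_1$ and $c_1\ge2$ give
\[
2\dim\g^f>(c_1-1)^2+c_2^2+\dots+c_m^2\ge(N-1)^2/m.
\]
Let $m$ be even. Put $\epsilon=c_{m+1}\in\{0,1\}$ and $\delta=c_1-c_m$. Then
$a\le\delta+\epsilon$. Replacing $c_1$ and $c_m$ by their mean, we get
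\[
2\dim\g^f\ge c_1^2+\dots+c_m^2-\delta\ge
\frac{(N-\epsilon)^2}m+\frac{\delta(\delta-2)}2.
\]
If $\epsilon=0$, this exceeds $(N-1)^2/m$. If $\epsilon=1$ and $\delta\ne1$, it is
at least $(N-1)^2/m$. Equality in the lemma then holds exactly when
$\delta\in\{0,2\}$ and $c_i=(c_1+c_m)/2$ for $1<i<m$, which gives rows I and IV.
If $\epsilon=\delta=1$, the partition is $(m+1,m,\dots,m,s)$ with $s<m$ odd, and
\[
2\dim\g^f-2|R|/m=(s-1)(m-1-s)/m.
\]
This gives rows II and III.
\end{proof}

Now fix a local system satisfying (i)--(iii). Condition (iii) is equivalent to
saying that $H$ is reductive and $\g^H=0$. Let $V$ be an $H$-module. The middle
extension to $\bb A^1$ of the associated local system has Euler characteristic
$\dim V^f-\mr{Sw}(V)$, where $\mr{Sw}$ is the irregularity, resp.\ the Swan
conductor, at $\infty$ (see \cite{Ka1}, \cite{Ka2}). Its $H^0$ is $V^H$ and its
$H^2$ vanishes. By (ii) we obtain
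\begin{equation}\label{eq:euler}
\dim V^H\ge\dim V^f-\frac{\dim V-\dim V^P}m.
\end{equation}
Note that $\dim V^f$ is the number of Jordan blocks of $f$ on $V$.

\begin{Lemma}\label{lem:inherit}
\begin{itemize}
\item[(a)] $H$ is connected and semisimple.
\item[(b)] $(\g,m,f)$ occurs in Table \ref{tab:main}, and $\g^P$ is a Cartan
subalgebra.
\item[(c)] Let $M$ be a connected semisimple subgroup containing $H$, and $\mf a$
a simple ideal of $\Lie M$. Then there is an induced local system for the simply
connected group of $\mf a$, and it satisfies \textup{(i)--(iii)}. In particular
$(\mf a,m,f_{\mf a})$ occurs in Table \ref{tab:main}, where $f_{\mf a}$ is the
projection of $f$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) A non-trivial irreducible module $V$ of $H/H^\circ$ would have $V^f=V$,
contradicting \eqref{eq:euler}. The centre of $H$ is finite since $\g^H=0$.

(b) The group $P$ lies in a maximal torus. In the $\ell$-adic case this holds
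because a finite $p$-group normalizes a maximal torus, and $p\nmid|W|$. So
\eqref{eq:euler} gives
\[
\dim\g^f\le(\dim\g-\dim\g^P)/m\le|R|/m.
\]
By Lemma \ref{lem:dim}, both inequalities are equalities.

(c) The Weyl group of $M$ is a subquotient of $W$. So $p$ divides neither its
order nor the order of the centre of the simply connected group of $\mf a$. The
induced local system for the adjoint group of $\mf a$ lifts to the simply
connected group, since $H^2$ of $\bb G_m$ with finite coefficients vanishes. After
a central Kummer twist the lift is unipotent at $0$. Lifting does not change the
slopes, as the centre has order prime to $p$. Finally, the image of $H$ is
reductive and $\mf a^H=0$.
\end{proof}

\section{Monodromy groups in classical simple Lie algebras}\label{sec:clas}

In this section $V$ is the natural module, of dimension $N$.

\subsection{$\g=\mf{sl}_N$}
Here $N=m$ and $f$ is principal. By Dynkin's theorem \cite{D}, a proper
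semisimple subalgebra containing $f$ is the principal $\mf{sl}_2$, or
$\mf{sp}_N$, or $\mf{so}_N$ with $N$ odd, or $\mr G_2$ with $N=7$. Lemma
\ref{lem:inherit}(c) excludes all of them except $\mf{sp}_N$. If $N$ is even, $f$
has $N/2$ blocks on $\Lambda^2V$, whereas $\dim\Lambda^2V/m=(N-1)/2$. So
\eqref{eq:euler} gives an invariant skew form. It is non-degenerate, as $V$ is
irreducible. Thus $\Lie H=\mf{sl}_N$ for odd $N$, and $\Lie H=\mf{sp}_N$ for even
$N$.

\subsection{$\g=\mf{sp}_N$}
Here $N=km$. The element $f$ has $mk^2$ blocks on $\End V$, and
$\dim(\End V)^P\ge N$. By \eqref{eq:euler}, $\dim\End_HV\ge k$. Since $\g^P$ is a
Cartan subalgebra, the $P$-module $V$ is multiplicity free. So $V$ is a sum of at
least $k$ pairwise non-isomorphic irreducible $H$-modules. As $f$ has type
$(m^k)$, there are exactly $k$ of them, each of dimension $m$.

By the previous case, $\Lie H$ acts on each summand as $\mf{sp}_m$. If
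$\Lie H\ne\mf{sp}_m^{\oplus k}$, then by Goursat's lemma two of the projections
differ by an automorphism of $\mf{sp}_m$. This automorphism is inner, so two
summands are isomorphic, a contradiction.

\subsection{$\g=\mf{so}_N$, $N\ge7$}
We assign the local system to a row according to rule (1) of Theorem
\ref{thm:B}. In rows II and IV the element $f$ has $k+1$ blocks, and
\eqref{eq:euler} gives $V^H\ne0$. So $H$ fixes a non-isotropic vector. Passing to
its orthogonal complement takes us to row I, resp.\ III.

Consider rows I and III. Then $V^H=0$, because either $f$ has no block of size
$1$, or $m=2$ and $V^P=0$. By \eqref{eq:euler}, $\dim V^P\le N-km\le1$. As $\g^P$
is a Cartan subalgebra, the $P$-module $V$ is multiplicity free.

\emph{The $H$-module $V$ is irreducible.} Otherwise, by (iii), it has a non-zero
orthogonal summand $V'$ which does not contain the block of size $m+1$. By
\eqref{eq:euler} the blocks of $V'$ have average size at least $m$, so their type
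is $(m^j)$. Then $f$ has $mj^2/2$ blocks on $\Lambda^2V'$, while
$\dim\Lambda^2V'/m=j(jm-1)/2$. Hence $H$ has invariants in
$\Lambda^2V'\subset\g$, contradicting (iii).

\emph{The algebra $\Lie H$ is simple.} Otherwise $V=V_1\otimes V_2$, with
non-trivial irreducible factors. After lifting to the simply connected cover of
$H$, we can apply \eqref{eq:euler} to them. So the blocks of each $V_i$ have
average size at least $m$, and $V$ has a block of size at least $2m-1$. This
forces $m=2$, and all blocks of $V_1$ and $V_2$ to have size $2$. Since $V$ has a
single block of size $3$, we get $N=4$, a contradiction.

The group $P$ lies in a torus of $H$, so the weights of $H$ on $V$ have
multiplicity one. Such modules are listed in \cite[Theorem 4.6.3]{H}. Keep only
the orthogonal ones. If $\Lie H\ne\g$, the possibilities are: $\mf{sl}_2$;
$\mf{sl}_{2j}$ on $\Lambda^j\bb C^{2j}$; $\mr G_2$ with $N=7$; and $\mf{so}_{N'}$,
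$N'\ge7$, on a spin or half-spin module.

The largest eigenvalue of $h$ on $V$ is $m$. We compare this with Lemma
\ref{lem:inherit}(c). For $\mf{sl}_2$ we get $m=2$ and $N=3$. For $\mf{sl}_{2j}$
we get $m=2j=j^2$ and $N=6$. For $\mf{so}_{N'}$ the induced local system has full
monodromy, so it belongs to row I or III. The largest eigenvalue of $h$ on
spinors is then $m(N'+1)/8$, resp.\ $mN'/8$. Hence $N'=7$ or $8$, and $N'=8$
gives $\Lie H=\g$.

So the only possible proper subalgebras are $\mr G_2\subset\mf{so}_7$ and
$\mf{spin}_7\subset\mf{so}_8$. They occur exactly when $S^H\ne0$ for an
$8$-dimensional spin or half-spin module $S$, and then $S^P\ne0$. Conversely, the
Jordan type of $f$ on $S$ is $(3,2,2,1)$, $(5,3)$, $(7,1)$ for $m=2,4,6$. By
\eqref{eq:euler}, $S^H\ne0$ whenever $S^P\ne0$ or $m=6$. For $m=4$ there is no
block of size $1$, so $S^H=0$ and hence $S^P=0$. This proves Theorem \ref{thm:B}
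for classical $\g$.

\section{Monodromy groups in exceptional Lie algebras}\label{sec:exc}

Suppose that $H\ne G$. By (iii), $H$ lies in a maximal connected subgroup $M$
which is semisimple. We go through Dynkin's list of these subgroups and his
decompositions of $\g$ under them \cite{D}. By Lemma \ref{lem:inherit}, the same
$m$ occurs in Table \ref{tab:main} for $\g$ and for all simple factors of $M$, and
it determines the projections of $f$.

There is no such $m$ for $\mr A_5+\mr A_1$ and $\mr C_4$ in $\mr E_6$, for
$\mr A_7$, $\mr A_5+\mr A_2$ and $\mr A_2$ in $\mr E_7$, and for $\mr A_8$ and
$\mr A_2+\mr A_1$ in $\mr E_8$.

Next consider the maximal subgroups of type $\mr A_1$, the subgroups
$\mr G_2+\mr A_1$ in $\mr F_4$ and $\mr E_7$, and $2\mr A_1$ in $\mr E_7$. Here
$m=2$, and a factor $\mr A_1$ has a constituent of dimension at least $5$ in $\g$.
This contradicts $(\ad f)^4=0$.

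In the cases of Table \ref{tab:max}, the $M$-module $\g$ has a summand on which
$h$ has an eigenvalue at least $2m$, again contradicting (i). Summands are named
by their dimensions. The $\mr C_3$-modules $14$ and $14'$ lie in
$\Lambda^2\bb C^6$ and $\Lambda^3\bb C^6$, and the $\mr C_2$-module $84$ is
$S^6\bb C^4$.

\begin{table}[H]\caption{Maximal subgroups excluded by the depth}\label{tab:max}
\def\arraystretch{1.1}
\begin{tabular}{l|l|l|l|l}
$\g$&$M$&$m$&summand&largest eigenvalue of $h$\\\hline\hline
$\mr G_2$&$2\mr A_1$&$2$&$(2,4)$&$4$\\\hline
$\mr F_4$&$2\mr A_2$&$3$&$(3,6)$&$6$\\
&$\mr C_3+\mr A_1$&$2$&$(14',2)$&$4$\\\hline
$\mr E_6$&$3\mr A_2$&$3$&$(3,3,3)$&$6$\\
&$\mr G_2+\mr A_2$&$3$&$(7,8)$&$6$\\
&$\mr G_2$&$3,6$&$64$&$6,16$\\
&$\mr A_2$&$3$&$35$&$10$\\\hline
$\mr E_7$&$\mr D_6+\mr A_1$&$2$&$(32,2)$&$4$\\
&$\mr F_4+\mr A_1$&$2$&$(26,3)$&$4$\\
&$\mr G_2+\mr C_3$&$2,6$&$(7,14)$&$4,14$\\\hline
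$\mr E_8$&$\mr D_8$&$2,4,8$&$128$&$4,8,16$\\
&$2\mr A_4$&$5$&$(5,10)$&$10$\\
&$\mr E_6+\mr A_2$&$3$&$(27,3)$&$6$\\
&$\mr E_7+\mr A_1$&$2$&$(56,2)$&$4$\\
&$\mr G_2+\mr F_4$&$2,3,6$&$(7,26)$&$4,6,14$\\
&$\mr C_2$&$2,4$&$84$&$6,18$
\end{tabular}
\end{table}

There remain
\[
\mr A_2\subset\mr G_2\ (m=3),\qquad \mr B_4\subset\mr F_4\ (m=2,4,8),\qquad
\mr F_4\subset\mr E_6\ (m=3,6,12).
\]
For all other pairs $(\g,m)$ we have proved that $H=G$. Let $V$ be the module of
dimension $7$, $26$, $27$, respectively. The number of Jordan blocks of $f$ on $V$
is $3$ in the first case, $14$, $8$, $4$ in the second, and $9$, $5$, $3$ in the
third.

This number exceeds $\dim V/m$, except for $\mr E_6$ with $m=3$, where the two are
equal. So \eqref{eq:euler} gives $V^H\ne0$, and hence $H\subseteq M$, provided
that $V^P\ne0$ in that one case. Conversely, in that case $H\subseteq\mr F_4$
implies $V^P\ne0$.

Finally, apply what has been proved to the local system for $M$. For $\mr A_2$
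with $m=3$, for $\mr F_4$ with $m=3,6,12$, and for $\mr B_4$ with $m=8$, we get
$H=M$. For $\mr B_4$ with $m=2,4$ we are in row IV. The spin module of $\mr B_4$ is
a sum of root spaces of $\mr F_4$, so it has no $P$-invariants, and
$\Lie H=\mf{so}_8$. This completes the proof of Theorem \ref{thm:B}.\qed

\section{Monodromy groups of generalized Kloosterman sheaves}\label{sec:kl}

To prove Theorem \ref{thm:C} we need the local monodromy at $\infty$. Its form was
predicted in \cite[\S7.1]{RY}. It was established by $p$-adic methods in
\cite{XY}, assuming $s_0=1$ for both $\mb G$ and $G$. Since we need all $\mb P$, we
give a direct argument by stationary phase.

We work over an algebraic closure $\Bbbk$ of the finite field, and fix a
non-degenerate invariant form on $\mb g=\Lie\mb G$. The barycentre $\xi$ of the
facet of $\mb P$ defines an automorphism $\theta=\Ad(\zeta^{m\xi})$, where $\zeta$
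is a primitive $m$-th root of unity. The functional $\phi$ is an element of $\mb g$
with $\theta\phi=\zeta^{-1}\phi$. Stability means that $\phi$ is regular
semisimple and that $\theta$ has no invariants in the cocharacter lattice
$\Lambda$ of its centralizer $\mb T$. The number $m$ is the order of an elliptic
regular element of $W$. For these facts see \cite{RLYG}, \cite{RY}. We identify
$\Lambda$ with the weight lattice of $G$, and put
\[
c(\mu)=-m(\phi,\mu)\in\Bbbk,\qquad \mu\in\Lambda.
\]
This homomorphism is \emph{regular}, that is, non-zero on every root of $G$.

We state Yun's results in the coordinate $u=z^{-1/m}$, after conjugation by
$u^{m\xi}$. Let $\mf G$ be the ind-group of maps
$g\colon\bb P^1\setminus\{u^m=1\}\to\mb G$ with $g(\zeta u)=\theta(g(u))$ and
$g(0)=1$. Expansion at $u=1$ embeds $\mf G$ as an open subset of the affine
Grassmannian $\mb G((u-1))/\mb G[[u-1]]$. Put $F(g)=(\phi,g'(0))$. Let
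$\mr{IC}_V$ be the Satake sheaf of a $G$-module $V$, and $\mathcal L_\psi$ the
Artin--Schreier sheaf. The following is proved in \cite[\S\S3,4]{Y}.
\begin{itemize}
\item[(Y1)] The pull-back under $z=\lambda^m$ of the sheaf attached to
$\mr{Kl}_{\mb P}(1,\phi)$ and $V$ is, up to the usual shift, the restriction to
$\bb G_m$ of the Fourier transform of $F_!\mr{IC}_V$. Its stalk at $\lambda$ is
$R\Gamma_c(\mf G,\mr{IC}_V\otimes\mathcal L_\psi(\lambda F))$, which is
concentrated in degree $0$.
\item[(Y2)] The monodromy at $0$ is tame and unipotent. Its class is the image of
the elliptic regular class of order $m$ under Lusztig's map, which is the class
listed for $(\g,m)$ in Table \ref{tab:main}.
\end{itemize}
The sign convention for $F$ plays no role. For $a\in\Bbbk$, let $\chi_a$ be the
character of wild inertia at $\infty$ defined by $\mathcal L_\psi(a\lambda)$.

\begin{Lemma}\label{lem:phase}
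Let $V$ be a minuscule or quasi-minuscule $G$-module. Then wild inertia acts on
$V$ by $\bigoplus_\mu\chi_{c(\mu)}$, the sum being over the weights of $V$ with
multiplicities.
\end{Lemma}

\begin{proof}
We first find the critical points of $F$ on the $\mb G[[u-1]]$-orbits. The
function $F$ is a homomorphism. For $Y\in\Lie\mf G$, the form
$(\phi,Y)\,du/u^2$ is invariant under $u\mapsto\zeta u$ and regular at $\infty$.
By the residue theorem,
\[
dF(Y)=(\phi,Y'(0))=-m\Res_{u=1}(\phi,Y)\,du/u^2.
\]
So the derivative of $F$ at $g$ in the direction of $Z\in\mb g[[u-1]]$ is
$-m\Res_{u=1}(\Ad(g)\phi,Z)\,du/u^2$. Thus $g$ is critical on its orbit if and only
if $\Ad(g)\phi$ has no pole at $u=1$. As $\phi$ is regular semisimple, this means
that $g\in\mb G[[u-1]]\,\mb T((u-1))$. Hence the critical points are exactly
\[
g_\mu(u)=\prod_{j=0}^{m-1}(\theta^{-j}\mu)(1-\zeta^ju),\qquad\mu\in\Lambda.
\]
These maps are regular at $\infty$ because $\sum_j\theta^j\mu=0$. The point $g_\mu$
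lies in the orbit indexed by $W\mu$, and $F(g_\mu)=c(\mu)$.

Let $n_a$ be the number of non-zero weights $\mu$ of $V$ with $c(\mu)=a$. These
weights are extremal. So each corresponding $g_\mu$ is an isolated critical point
on the open orbit in the support of $\mr{IC}_V$. By Deligne's Milnor formula
\cite[XVI]{SGA}, the vanishing cycles at $g_\mu$ are non-zero. Compactify $F$ and
use proper base change. Each $g_\mu$ is isolated in the support of the vanishing
cycle complex, so it contributes a non-zero direct summand in perverse degree $0$.
Let $\Phi_a$ be the space of vanishing cycles of ${}^p\!H^0(F_!\mr{IC}_V)$ at $a$.
We conclude that $\dim\Phi_a\ge n_a$.

Now apply (Y1) and Laumon's principle of stationary phase \cite[2.3.3, 2.4.3]{L}.
At $\lambda=\infty$, the sheaf has a direct summand
$\bigoplus_a\mathcal L_\psi(a\lambda)\otimes\Psi_a$. Here $\Psi_a$ has slopes less
than $1$ and rank $\dim\Phi_a+\mr{Sw}(\Phi_a)$, and it is tame if $\Phi_a$ is.

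If $V$ is minuscule, then $\sum_an_a=\dim V$. So every $\Psi_a$ is tame of rank
$n_a$, and we are done. If $V$ is quasi-minuscule, then $n_0=0$. Since $P$ lies in
a torus, $\dim V^P$ is at least the multiplicity of the zero weight. The summands
with $a\ne0$ have no $P$-invariants, so their total rank is at most $\sum_an_a$.
Again each $\Psi_a$ with $a\ne0$ is tame of rank $n_a$, and $P$ acts trivially on
the complement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Condition (i) follows from (Y2). Let $T$ be a maximal torus containing $P$. Take
for $V$ the adjoint module in types $\mr A$, $\mr D$, $\mr E$, the natural module in
types $\mr B$, $\mr C$, and the smallest non-trivial module in types $\mr G_2$,
$\mr F_4$. Its weights span a sublattice of $\Lambda$ of index prime to $p$. By
Lemma \ref{lem:phase}, there is a homomorphism $c'\colon\Lambda\to\Bbbk$ such that
each weight $\mu$ of $T$ restricts to $\chi_{c'(\mu)}$ on wild inertia. This
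proves (ii). Moreover $c$ and $c'$ take the same values, with multiplicities, on
the weights of $V$.

We claim that $c'$ is regular. This is clear in types $\mr A$, $\mr D$, $\mr E$. In
types $\mr B$, $\mr C$, $\mr G_2$, regularity means that the values on the weights
of $V$ are distinct. In type $\mr F_4$, write the short roots as
$\pm x_i\pm x_j$, and let $e_1,\dots,e_4$ be the elementary symmetric functions of
the $x_i^2$. The power sums of the short roots of degrees $2$, $6$, $8$, $12$ are
\[
12e_1,\qquad -144e_3,\qquad 80(e_2^2+12e_4),\qquad 240e_2(e_2^2-36e_4),
\]
the second modulo $e_1$, and the last two modulo $e_1$ and $e_3$. For $p>5$ their
only common zero is $0$. The product of their degrees is $|W|$, so they generate
the $W$-invariants. Hence $c'\in Wc$, and the claim follows.

Thus $\g^P=\Lie T$, and the image $I$ of inertia at $\infty$ normalizes $T$. A
generator of tame inertia multiplies $\lambda$ by a primitive $m$-th root of unity.
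So its image $w\in W$ multiplies $c'$ by such a root. As $p\nmid|W|$, this regular
eigenvector lifts to characteristic $0$. By Springer's theorem
\cite[Theorem 4.2]{S}, $w$ belongs to the regular class of order $m$, which is
elliptic. Hence $\g^I=0$.

The Zariski closure of $I$ is reductive, since it normalizes $T$. If it lay in a
proper parabolic subgroup, it would lie in a Levi factor, and then $\g^I\ne0$. This
proves (iii). The modules in (1)--(3) are minuscule, so the last assertion of the
theorem follows from Lemma \ref{lem:phase}.
\end{proof}

\end{document}
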